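\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cN}{\mathscr N}
\newcommand{\cP}{\mathscr P}
\newcommand{\cT}{\mathscr T}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\bf Hard Disks among Random Impurities: Unique Continuation,
Metastates and Orientational Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider hard disks, and planar hard-core particles with step potentials,
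in an arbitrarily weak random potential of finite range. The potential is
generated by Poisson impurities of random strength or by Gaussian noise. A
unique continuation argument for the equilibrium BBGKY hierarchy shows that
the translation-covariant metastate is unique at every activity and
temperature. Consequently all Gibbs states have the same spatial averages,
including those of observables not coupled to the disorder. There is no
long-range orientational order, and the pressure is continuously
differentiable.
\end{abstract}

\section{Introduction}

Imry and Ma \cite{IM} predicted, and Aizenman and Wehr \cite{AW} proved, that
in two dimensions an arbitrarily weak random field removes any discontinuity
of the observable to which it is coupled. Dario, Harel and Peled \cite{DHP}
made this quantitative and showed that all translation-covariant states agree
on that observable. In monotone models this is enough to determine the state;
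see \cite{ACHP,JKK} for recent work on lattice gases. Without monotonicity
these results do not control other observables, and an order parameter which
is not coupled to the disorder can survive it \cite{GAL}.

The distinction matters for planar crystals. They do not break translation
symmetry \cite{Mer,Ric}, so their long-range order is that of the bond
directions, as simulations of hard disks show \cite{BK}. This is a
two-particle observable, whereas a random substrate couples only to the
one-particle density. Weak pinning is expected to create dislocations at very
large scales \cite{LG}, but simulations and experiments still see
orientational correlations across the sample \cite{CF,DHLMK}. We know of no
published proof that pinning destroys long-range orientational order. We give
one for hard disks at every activity, as a consequence of a uniqueness theorem
for all local statistics. The disorder has finite range and need be neither
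Gaussian nor smooth.

The argument of \cite{AW} shows that two competing random states have the same
mean \emph{truncated} correlation functions. This is not enough: the states
may be random even after conditioning on the disorder, and then only
combinations such as $\E[\rho(x,y)-\rho(x)\rho(y)]$ are known to agree. We
separate the terms in two steps. The first term jumps when the disks touch and
the second does not, so they can be told apart at contact. We then move
clusters away from contact by rigid translation. This produces only further
particles in contact with the moving cluster, and these are again covered by
the first step. The equations used are the stationary BBGKY hierarchy (see
e.g.\ \cite{GS}), and we iterate them with the counting familiar from
Lanford's work \cite{Lan}.

The model is as follows. Let $\Omega$ be the set of all $\omega\subset\R^2$
whose points are at mutual distance at least $1$. In the vague topology
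$\Omega$ is compact and metrizable, and so is the space $\cP(\Omega)$ of
probability measures on it. A finite nonempty element of $\Omega$ is called a
\emph{cluster}. Write $\la\psi,\omega\ra=\sum_{x\in\omega}\psi(x)$ and
$\tau_x\omega=\omega-x$. Let $\phi:[1,\infty)\to\R$ be right-continuous,
compactly supported and of bounded variation. For $\beta>0$ put
\[
f(x)=\begin{cases}0,&|x|\le1,\\ e^{-\beta\phi(|x|)},&|x|>1,\end{cases}
\qquad f_\omega(y)=\prod_{x\in\omega}f(y-x).
\]
Hard disks correspond to $\phi=0$. Because of the hard core there is $M\ge1$
with $f_\omega\le M$ for all $\omega\in\Omega$.

The random potential is $h=\varepsilon\,u*\xi$, where $\varepsilon>0$ and $u$
is radial, Lipschitz and compactly supported. The noise $\xi$ is one of the
following.
\begin{enumerate}
\item[(P)] $\xi=\sum_ia_i\delta_{y_i}$, where $(y_i,a_i)$ is a Poisson process
of intensity $\dd y\,\pi(\dd a)$ and $\pi$ is a finite measure on $\R$ with
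bounded support.
\item[(G)] $\xi$ is Gaussian white noise.
\end{enumerate}
Given an activity $z>0$, let $\cG(h)$ be the set of Gibbs states. These are
the $\Gamma\in\cP(\Omega)$ such that
\begin{equation}\label{GNZ}
\int\sum_{x\in\omega}v(x,\omega\setminus x)\,\Gamma(\dd\omega)
=z\int_{\R^2}e^{-h(x)}\int v(x,\omega)f_\omega(x)\,\Gamma(\dd\omega)\,\dd x
\end{equation}
for all measurable $v\ge0$. This is equivalent to the DLR equations \cite{NZ}.

Fix an integer $r\ge2$ such that $\phi(|x|)=u(x)=0$ for $|x|\ge r$. Put
$Q_j=j+[0,1)^2$ for $j\in\Z^2$, and $\Lambda_L=[-L,L)^2$ for integers $L>r$.
Constants $C$ may change from line to line.

Section 2 proves uniqueness of the metastate. Section 3 treats spatial averages
under arbitrary boundary conditions, and Section 4 gives the consequences for
orientational order and for the pressure.

\section{Uniqueness of the metastate}

We work under the following assumption.

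\paragraph{(A)} \emph{(i) $\phi$ is constant on every open interval on which
it is continuous.}

\emph{(ii) The Fourier transform of $u$ has no zero in $\R^2$. In case {\rm(P)}
the support of $\pi$ is an infinite set.}

\medskip
For a bounded Borel set $\Lambda$ let $\xi_\Lambda$ be the restriction of
$\xi$ to $\Lambda$, and let $h_\Lambda=\varepsilon\,u*\xi_\Lambda$. This is a
continuous function of compact support. Besides Euclidean invariance and
independence over disjoint sets, we use two properties of the noise. First, the
variables $\zeta_j=\sup|h_{Q_j}|$ are i.i.d.\ and
\begin{equation}\label{mom}
\E e^{c\zeta_0}<\infty\quad\text{for all }c>0.
\end{equation}
In case (G) this follows from Fernique's theorem. Second, let $\cH_L$ be the
support of the law of $h_{\Lambda_L}$ for the uniform norm, and let
$u_y=u(\cdot-y)$. Then
\begin{equation}\label{supp}
\cH_L+t\,u_y\subset\cH_L,\qquad y\in\Lambda_L,\ t\in T,
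\end{equation}
where $T\subset\R$ has a finite accumulation point. In case (G) one takes
$T=\R$, by the Cameron--Martin theorem. In case (P) one takes
$T=\varepsilon\supp\pi$, since adding an independent point to a finite Poisson
process gives an absolutely continuous law.

For $\psi\in C_c(\R^2)$ let
$\Gamma^\psi=e^{-\la\psi,\cdot\ra}\Gamma/\Gamma(e^{-\la\psi,\cdot\ra})$.
Following \cite{AW,NS}, a \emph{metastate} is the law of a random pair
$(\xi,\Gamma)$ such that
\begin{enumerate}
\item[(M1)] $\xi$ has the prescribed law and $\Gamma\in\cG(h)$ almost surely;
\item[(M2)] the law is invariant under simultaneous translations of $\xi$ and
$\Gamma$;
\item[(M3)] $\xi_\Lambda$ is independent of
$(\xi_{\Lambda^c},\Gamma^{-h_\Lambda})$ for every bounded Borel set $\Lambda$.
\end{enumerate}
Metastates exist by Proposition \ref{Plim} below.

\begin{thm}\label{Tuniq}
Assume {\bf (A)}. For all $z,\beta,\varepsilon>0$ there is at most one
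metastate.
\end{thm}

\begin{proof}
Take two metastates, with expectations $\E^\pm$, and let $\kappa^\pm_\xi$ be
the conditional laws of $\Gamma$ given $\xi$. For a bounded measurable function
$\Phi$ of $\Gamma$ put
\[
\Delta\Phi=\int\Phi\,\dd(\kappa^+_\xi-\kappa^-_\xi),\qquad
\cN=\{\Phi:\ \Delta\Phi=0\text{ a.s.}\}.
\]
For finite $X\subset\R^2$ consider the following function of $\Gamma$:
\[
K(X)=\int\prod_{x\in X}f_\omega(x)\,\Gamma(\dd\omega)
=\int\prod_{y\in\omega}f_X(y)\,\Gamma(\dd\omega)\in[0,M^{|X|}].
\]
By iteration of \eqref{GNZ}, the correlation functions of $\Gamma\in\cG(h)$
are
\begin{equation}\label{rho}
\rho(X)=z^{|X|}e^{-\la h,X\ra}K(X)\prod_{\{x,x'\}\subset X}f(x-x').
\end{equation}
In particular a fixed circle almost surely carries no particle. As $f$ is
continuous outside countably many circles, $K(X)$ is continuous in the points
of $X$.

A \emph{monomial} is a product $\Phi=\prod_{l=1}^kK(X_l)$ over clusters, and
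its degree is $\sum_l|X_l|$. By dominated convergence, membership of a monomial
in $\cN$ is preserved under limits of the points. Define
\begin{equation}\label{Dw}
D_w\Phi=\sum_{i=1}^kf_{X_i}(w)K(X_i\cup w)\prod_{l\ne i}K(X_l)-k\,K(w)\Phi .
\end{equation}
Lemmas \ref{Ldiff}, \ref{LAW} and \ref{Lcont} below give, respectively, the
following facts.
\begin{enumerate}
\item[(a)] If a monomial $\Phi$ is in $\cN$, then $D_w\Phi\in\cN$ for almost
every $w$.
\item[(b)] $K(w)\in\cN$ for every $w$.
\item[(c)] If $\prod_lK(X_l)\in\cN$ and the $X_l$ are pairwise disjoint as sets
of points, then $\prod_lK(X_l+a_l)\in\cN$ for all $a_1,\dots,a_k\in\R^2$.
\end{enumerate}

Call a monomial \emph{strict} if, within each of its clusters, all mutual
distances exceed $1$. We show by induction on the degree that strict monomials
belong to $\cN$. Degree one is (b). Assume the claim in degree $n$, and let
$\prod_{l=1}^kK(X_l)$ be strict of degree $n$.

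Choose pairwise disjoint translates $X_l'$ of the $X_l$, each with a point in
the open disk $B(0,\frac12)$. For $w$ in this disk all $f_{X_l'}(w)$ vanish. By
the induction hypothesis and (a), $K(w)\prod_lK(X_l')\in\cN$ for some such
$w\notin\bigcup_lX_l'$. Hence, by (c),
\begin{equation}\label{single}
K(w)\prod_{l=1}^kK(X_l+a_l)\in\cN\quad\text{for all }w,a_1,\dots,a_k.
\end{equation}

Next let $\dist(w,X_1)>1$. Choose new translates $X_2',\dots,X_k'$, each with a
point in $B(w,\frac12)$, so that $X_1,X_2',\dots,X_k'$ are pairwise disjoint.
For $w'$ near $w$ we have $f_{X_1}(w')>0$ and $f_{X_l'}(w')=0$ for $l\ge2$. So
(a) and \eqref{single} give $K(X_1\cup w')\prod_{l\ge2}K(X_l')\in\cN$ for
almost every $w'$ near $w$. Applying (c) and letting $w'\to w$, we get
\begin{equation}\label{grow}
K(X_1\cup w)\prod_{l\ge2}K(X_l)\in\cN .
\end{equation}
Every strict monomial of degree $n+1$ has the form \eqref{single} or
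\eqref{grow}, so the induction is complete.

By continuity, for almost every $\xi$ we have $\Delta\Phi=0$ for all strict
monomials at once. If $F$ is a product of functions $\la\psi,\cdot\ra$ with
$\psi\in C_c(\R^2)$, then $\Gamma(F)$ is a linear combination of integrals of
the functions \eqref{rho}. Thus $\kappa_\xi^+$ and $\kappa_\xi^-$ give the same
mean to every product $\Gamma(F_1)\cdots\Gamma(F_k)$ with $F_i$ of this form.
The Stone--Weierstrass theorem, applied on $\Omega$ and then on $\cP(\Omega)$,
gives $\kappa_\xi^+=\kappa_\xi^-$.
\end{proof}

In the lemmas we keep the notation of this proof.

\begin{lem}\label{Ldiff}
If a monomial $\Phi$ belongs to $\cN$, then $D_w\Phi\in\cN$ for almost every
$w\in\R^2$.
\end{lem}

\begin{proof}
Write $\Phi^\psi(\Gamma)=\Phi(\Gamma^\psi)$ and $\Lambda=\Lambda_L$. For
deterministic continuous $q$ vanishing outside $\Lambda_{L+r}$ let
\[
\Theta(q)=\E^+\Phi(\Gamma^{q-h_\Lambda})-\E^-\Phi(\Gamma^{q-h_\Lambda}).
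\]
This is continuous in $q$ for the uniform norm. By (M3),
$\E[\Delta\Phi^\psi\,|\,\xi_\Lambda]=\Theta(h_\Lambda+\psi)$. Taking $\psi=0$
shows that $\Theta$ vanishes on $\cH_L$. By \eqref{supp} the conditional
expectation then vanishes for $\psi=tu_y$ with $y\in\Lambda$ and $t\in T$.
Letting $L\to\infty$, we find $\Phi^{tu_y}\in\cN$ for all $y\in\R^2$ and
$t\in T$.

Fix a bounded function $\varphi$ of $\xi$. Since $\la u_y,\cdot\ra$ is bounded
on $\Omega$, the function $t\mapsto\E[\varphi\,\Delta\Phi^{tu_y}]$ is real
analytic on $\R$. It vanishes on $T$, hence everywhere. By \eqref{GNZ},
\[
\frac{\dd}{\dd t}\Big|_{t=0}K(X)^{t\psi}
=-z\int\psi(w)e^{-h(w)}\big\{f_X(w)K(X\cup w)-K(X)K(w)\big\}\,\dd w .
\]
So the bounded function
$b_\varphi(w)=\E[\varphi\,e^{-h(w)}\Delta D_w\Phi]$ satisfies
$\int u_yb_\varphi=0$ for all $y$. Wiener's Tauberian theorem states that the
translates of an integrable function with nowhere vanishing Fourier transform
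span a dense subspace of $L^1$. Hence $b_\varphi=0$ almost everywhere. It
remains to let $\varphi$ run over the indicators of a countable generating
algebra.
\end{proof}

We next bound the effect of boundary conditions, in a form that also serves
Section 3. Let $F\in C(\Omega)$ be \emph{local}, meaning that it depends only
on the points in a bounded set. Put $A_L=\int_{\Lambda_L}F\circ\tau_x\,\dd x$.
With $\omega'=\omega\setminus\Lambda_L$ and $X=\{x_1,\dots,x_n\}$, let
\begin{equation}\label{Z}
Z_L(q,t;\omega)=\sum_{n\ge0}\frac{z^n}{n!}\int_{\Lambda_L^n}
e^{tA_L(X\cup\omega')-\la q,X\ra}
\prod_{i<j}f(x_i-x_j)\prod_if_{\omega'}(x_i)\,\dd X .
\end{equation}
The integrand is zero unless $X\cup\omega'\in\Omega$. Let
$\gamma_L(\cdot\,|\,\omega)$ be the law of $X\cup\omega'$ under the normalized
weights of $Z_L(h,0;\omega)$. The DLR equations state that
$\Gamma=\int\gamma_L(\cdot\,|\,\omega)\Gamma(\dd\omega)$ for
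$\Gamma\in\cG(h)$.

\begin{lem}\label{Lbd}
There is a constant $C$, depending on $F$, such that for $q\in\{0,h\}$,
$|t|\le1$ and $\omega\in\Omega$,
\[
\Big|\log\frac{Z_L(q,t;\omega)}{Z_L(q,t;\emptyset)}\Big|\le B_L
:=C\sum_{j:\ \dist(Q_j,\partial\Lambda_L)\le2r}(1+\zeta_j).
\]
\end{lem}

\begin{proof}
Let $Z'$ be the part of $Z_L(q,t;\emptyset)$ with $X\subset\Lambda_{L-r}$.
Changing a configuration outside $\Lambda_{L-r}$ changes $A_L$ by at most $CL$,
and points of $\Lambda_{L-r}$ do not interact with $\omega'$. Add the points of
the layer $\Lambda_L\setminus\Lambda_{L-r}$ one at a time. Each contributes
pair factors at most $M$, and a unit square holds at most four points.
Therefore
\[
e^{-CL}\le\frac{Z_L(q,t;\omega)}{Z'}\le e^{CL}
\prod_{Q_j\subset\Lambda_L\setminus\Lambda_{L-r}}\ \sum_{n=0}^4
\big(zMe^{\sup_{Q_j}|h|}\big)^n
\]
for every $\omega$, including $\omega=\emptyset$.
\end{proof}

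The next lemma is the argument of Aizenman and Wehr \cite{AW}, adapted to the
present model.

\begin{lem}\label{LAW}
$K(w)\in\cN$ for every $w\in\R^2$.
\end{lem}

\begin{proof}
For a finite union $\Lambda$ of squares $Q_j$ let
\[
W_\Lambda=-\log\Gamma\big(e^{\la h_\Lambda,\cdot\ra}\big)
=\log\Gamma^{-h_\Lambda}\big(e^{-\la h_\Lambda,\cdot\ra}\big).
\]
It is square integrable by \eqref{mom}. Let $G_\Lambda$ be the variable
$\E^+[W_\Lambda|\xi_\Lambda]-\E^-[W_\Lambda|\xi_\Lambda]$ minus its mean. For
$\Lambda'\subset\Lambda$, the difference
\[
W_\Lambda-W_{\Lambda'}=-\log\Gamma^{-h_{\Lambda'}}
\big(e^{\la h_{\Lambda\setminus\Lambda'},\cdot\ra}\big)
\]
is independent of $\xi_{\Lambda'}$ by (M3). Thus
$\E[G_\Lambda|\xi_{\Lambda'}]=G_{\Lambda'}$. It follows that in the orthogonal
(Hoeffding) decomposition $G_\Lambda=\sum_{S\subset\Lambda}g_S$, over nonempty
unions $S$ of unit squares, the terms $g_S=g_S(\xi_S)$ do not depend on
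$\Lambda$. By (M2) they are covariant under $\Z^2$.

Now take $\Lambda=\Lambda_L$, and $F=0$ in Lemma \ref{Lbd}. Enlarging $C$, we
have $|\la h_\Lambda,\omega\ra-\la h,\omega\cap\Lambda\ra|\le B_L$. By the DLR
equations,
\[
\int e^{\la h,\omega\cap\Lambda\ra}\,\Gamma(\dd\omega)
=\int\frac{Z_L(0,0;\omega)}{Z_L(h,0;\omega)}\,\Gamma(\dd\omega).
\]
So $W_\Lambda$ is within $3B_L$ of
$\log\{Z_L(h,0;\emptyset)/Z_L(0,0;\emptyset)\}$, which does not involve
$\Gamma$. Consequently $|G_\Lambda|\le6\E[B_L|\xi_\Lambda]+6\E B_L$. The mean
and the variance of $B_L$ are $O(L)$, so for some $C_1$
\begin{equation}\label{Gbd}
\E G_{\Lambda_L}^2\le C_1L^2,\qquad
\lim_{L\to\infty}\mathbb P(|G_{\Lambda_L}|>C_1L)=0.
\end{equation}

Let $\sigma^2=\sum_{[S]}\E g_S^2$, summed over translation classes. The number
of translates of $S$ inside $\Lambda_L$ is at most $|\Lambda_L|$ and is
asymptotic to it. Hence $\sigma^2<\infty$ by \eqref{Gbd}. Given $\eta>0$, keep
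finitely many classes whose variances add up to at least $\sigma^2-\eta$. The
discarded part of $G_{\Lambda_L}$ has variance at most $\eta|\Lambda_L|$. Up to
$O(L)$ orthogonal boundary terms, the retained part is the sum over
$\Lambda_L\cap\Z^2$ of a stationary, finitely dependent field of orthogonal
centred variables. The central limit theorem for such fields, followed by
$\eta\to0$, gives
\[
|\Lambda_L|^{-1/2}G_{\Lambda_L}\Longrightarrow N(0,\sigma^2).
\]
By \eqref{Gbd} the limit has bounded support. Thus $\sigma=0$, and every
$G_\Lambda$ vanishes.

For $\Lambda=\Lambda_L$ put
\[
\Theta(q)=\E^+\log\Gamma^{-h_\Lambda}(e^{-\la q,\cdot\ra})
-\E^-\log\Gamma^{-h_\Lambda}(e^{-\la q,\cdot\ra}).
\]
By (M3), $G_\Lambda=0$ means that this continuous function is constant on
$\cH_L$. Also by (M3),
\[
\E\big[\Delta\log\Gamma(e^{-\la\psi,\cdot\ra})\,\big|\,\xi_\Lambda\big]
=\Theta(h_\Lambda+\psi)-\Theta(h_\Lambda).
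\]
So $\log\Gamma(e^{-t\la u_y,\cdot\ra})\in\cN$ for $t\in T$ and all $y$. Its
derivative at $t=0$ is $-z\int u_y(w)e^{-h(w)}K(w)\,\dd w$. The second
paragraph of the proof of Lemma \ref{Ldiff} now gives $K(w)\in\cN$ for almost
every $w$, and continuity gives it for every $w$.
\end{proof}

We turn to unique continuation. Here $\nabla f_Y$ denotes the distributional
gradient.

\begin{lem}\label{Lhier}
For every cluster $Y$, the gradient $\nabla f_Y$ is a vector measure without
atoms, of total variation at most $C|Y|$, supported in
$\{1\le\dist(\cdot,Y)\le r\}$. If $\Gamma\in\cG(h)$ and $\nu$ is a unit vector,
then $t\mapsto K(Y+t\nu)$ is $C^1$ and
\begin{equation}\label{hier}
\frac{\dd}{\dd t}K(Y+t\nu)
=-z\int e^{-h(y+t\nu)}K\big((Y\cup y)+t\nu\big)\ \nu\cdot\nabla f_Y(\dd y).
\end{equation}
\end{lem}

\begin{proof}
Since $f-1$ has bounded variation, telescoping the product gives
\[
\|f_Y(\cdot-a)-f_Y\|_1\le M^2|Y|\,\|f(\cdot-a)-f\|_1\le C|Y||a|.
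\]
This bounds the total variation. The gradient of a planar function of bounded
variation has no atoms. The support is as stated because $f_Y=0$ within
distance $1$ of $Y$ and $f_Y=1$ beyond distance $r$.

It suffices to prove \eqref{hier} at $t=0$. Put $g_s=f_Y(\cdot-s\nu)-f_Y$ and
expand
\[
\prod_{y\in\omega}f_{Y+s\nu}(y)=\sum_{X\subset\omega}\
\prod_{y\in X}g_s(y)\prod_{y\in\omega\setminus X}f_Y(y).
\]
For $|s|\le1$, only a bounded number of points of $\omega$ matter. The
correlation functions are locally bounded and $\|g_s\|_1=O(s)$, so the terms
with $|X|\ge2$ have $\Gamma$-mean $O(s^2)$. By \eqref{GNZ}, the terms with
$|X|=1$ contribute
\[
z\int g_s(y)e^{-h(y)}K(Y\cup y)\,\dd y .
\]
The measures $s^{-1}g_s(y)\,\dd y$ converge weakly to $-\nu\cdot\nabla f_Y$,
and the other factors are continuous in $y$. This proves \eqref{hier}. Its
right-hand side is continuous in $t$.
\end{proof}

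\begin{lem}\label{Lcont}
If $\prod_lK(X_l)\in\cN$ and the clusters $X_l$ are pairwise disjoint, then
$\prod_lK(X_l+a_l)\in\cN$ for all $a_1,\dots,a_k\in\R^2$.
\end{lem}

\begin{proof}
It suffices to move one cluster. Indeed, for almost every $(a_l)$ we can move
the clusters one after another, disjointness holding after each move, and the
remaining $(a_l)$ are reached by continuity. So write the monomial as
$\Phi K(Y)$, where $Y$ is the cluster to be moved. Let $X$ be the union of the
other clusters, so that $X\cap Y=\emptyset$. We allow $\Phi=1$ and
$X=\emptyset$.

\medskip\noindent
\emph{Step 1: $\Phi K(Y\cup y)\in\cN$ for every $y\in\supp\nabla f_Y$.}

Let $J$ be the countable set consisting of $1$ and the discontinuity points of
$\phi$, and let
\[
E=\bigcup_{x\in Y}\big\{y:\ |y-x|\in J,\ \dist(y,Y\setminus x)>1\big\}.
\]
Take $y\in E$, with corresponding point $x\in Y$, and assume that
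$|y-x'|\notin J$ for every other $x'\in X\cup Y$. Distinct circles meet in
finite sets, so this excludes only countably many points from the open arcs
that form $E$.

By Lemma \ref{Ldiff}, $D_w(\Phi K(Y))\in\cN$ for almost every $w$. All terms of
\eqref{Dw} are continuous at $w=y$, except
\[
f(w-x)\,f_{Y\setminus x}(w)\,\Phi K(Y\cup w).
\]
In this term the first factor has different limits from the two sides of the
circle $|w-x|=|y-x|$. The other factors are continuous at $y$, and
$f_{Y\setminus x}(y)>0$. Let $w\to y$ from each side, avoiding the exceptional
null set, and subtract. This gives $\Phi K(Y\cup y)\in\cN$. By continuity the
same holds for all $y\in\overline E$.

It remains to check that $\supp\nabla f_Y\subset\overline E$. Let $V$ be an
open disk disjoint from $E$. A point of $V$ at distance exactly $1$ from $Y$
must lie on two unit circles centred in $Y$, so there are finitely many such
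points. Removing them leaves $V$ connected. Hence either $\dist(\cdot,Y)\le1$ on
$V$, or $\dist(\cdot,Y)\ge1$ on $V$. In the first case $f_Y=0$ on $V$. In the
second case the inequality is strict, as $V$ is open. Then for each $x\in Y$
the open interval $\{|y-x|:y\in V\}$ misses $J$, and $f_Y$ is constant on $V$
by {\bf (A)}(i).

\medskip\noindent
\emph{Step 2: translation.}

Let $\cT$ be the smallest family of clusters which contains $Y$ and is closed
under
\[
S\mapsto S\cup y,\qquad y\in\supp\nabla f_S\setminus X.
\]
Its members are disjoint from $X$. Fix a unit vector $\nu$ and put
$m_S(t)=\Delta\big(\Phi K(S+t\nu)\big)$. For almost every $\xi$ this is
continuous in $t$ and in the points of $S$, so null sets can be chosen
independently of both. Repeated use of Step 1 gives $m_S(0)=0$ for all
$S\in\cT$.

Suppose that $m_S(t_0)=0$ for all $S\in\cT$. Multiply \eqref{hier} by $\Phi$,
integrate in $t$ and apply $\Delta$. Since $h$ depends only on $\xi$,
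\begin{equation}\label{volt}
m_S(t)=-z\int_{t_0}^t\dd s\int e^{-h(y+s\nu)}\,m_{S\cup y}(s)\
\nu\cdot\nabla f_S(\dd y).
\end{equation}
As $\nabla f_S$ has no atoms, $S\cup y\in\cT$ for $|\nabla f_S|$-almost every
$y$. We may therefore iterate \eqref{volt} any number $N$ of times.

Let $t_0\le t\le t_0+1$. The added points $y_1,\dots,y_N$ have mutual distances
at least $1$. So for $s_i\in[t_0,t]$ we have
\[
\sum_{i=1}^N|h(y_i+s_i\nu)|\le C\sum_{j\in I}\zeta_j
\]
with a nonrandom set $I$ of at most $CN$ sites. By \eqref{mom} and
independence, $\E\prod_ie^{-h(y_i+s_i\nu)}\le C^N$. Using
$|m_S|\le2\|\Phi\|_\infty M^{|S|}$ and the variation bound of Lemma
\ref{Lhier}, we obtain, with $n=|S|$,
\begin{align*}
\E|m_S(t)|&\le2\|\Phi\|_\infty M^{n+N}C^N\,n(n+1)\cdots(n+N-1)\,
\frac{(t-t_0)^N}{N!}\\
&\le2\|\Phi\|_\infty(2M)^n\big\{2MC(t-t_0)\big\}^N .
\end{align*}
Here $C$ does not depend on $S$, $N$ or $t_0$. Letting $N\to\infty$ shows that
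all $m_S$ with $S\in\cT$ vanish on $[t_0,t_0+\delta]$, where
$\delta=\min\{1,(4MC)^{-1}\}$. Repeating the argument gives $m_Y(t)=0$ for all
$t\ge0$. Since $\nu$ was arbitrary, the lemma follows.
\end{proof}

\paragraph{Example 2.1} Condition {\bf (A)}(i) holds for hard disks, for the
square-well and square-shoulder models, and for every potential with finitely
many steps. It also holds after an arbitrarily small change of any $\phi$ of
bounded variation: add $\delta\sum_n2^{-n}1_{[1,r_n)}$, where the $r_n$ are
continuity points of $\phi$ and are dense in $(1,r)$.

Condition {\bf (A)}(ii) holds for $u(x)=(1-|x|/\ell)_+^2$ with any $\ell>0$,
and with strengths uniformly distributed on an interval. Indeed, for $\ell=1$
the same profile on $\R^3$ has Fourier transform
$8\pi k^{-5}(2k+k\cos k-3\sin k)>0$ at wave number $k$, and the planar
transform is obtained by integrating this along lines.

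\section{Spatial averages}

Assume {\bf (A)} from now on. We first show that the metastate is the limit of
finite systems, also under small perturbations. Write
$\lambda=(z,\beta,\varepsilon)$ and fix a local $F\in C(\Omega)$. Let
$\Gamma_{L,t}^\lambda$ be the probability measure given by the normalized
weights of $Z_L(h,t;\emptyset)$. Let $\Q^\lambda_{L,t}$ be the law of
$(\tau_U\xi,\tau_U\Gamma^\lambda_{L,t})$, where $U$ is uniform on $\Lambda_L$
and independent of $\xi$.

A \emph{test function} is a function $\Psi(\xi,\Gamma)$ which is measurable in
$\xi$, continuous in $\Gamma$, and satisfies $\E\sup_\Gamma|\Psi|<\infty$.

\begin{prp}\label{Plim}
For each $\lambda\in(0,\infty)^3$ there is exactly one metastate $\Q^\lambda$.
If $L_n\to\infty$, $t_n\to0$ and $\lambda_n\to\lambda$, then
\[
\int\Psi\,\dd\Q^{\lambda_n}_{L_n,t_n}\longrightarrow\int\Psi\,\dd\Q^\lambda
\]
for every test function $\Psi$.
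\end{prp}

\begin{proof}
Put $\Q_n=\Q^{\lambda_n}_{L_n,t_n}$. These laws have the same $\xi$-marginal,
and $\cP(\Omega)$ is compact. They are bounded positive functionals on the
separable Banach space of test functions. By weak-$*$ compactness, every
subsequence has a further subsequence converging on test functions to a law
$\Q$ with that marginal. By Theorem \ref{Tuniq}, it is enough to show that $\Q$
is a metastate.

For $v\in C_c(\R^2\times\Omega)$ let $R_v(\xi,\Gamma)$ be the difference of the
two sides of \eqref{GNZ} at parameter $\lambda$. It is continuous in $\Gamma$,
because $\omega_n\to\omega$ implies $f_{\omega_n}\to f_\omega$ almost
everywhere. With probability tending to one, the spatial support of $v$ lies in
$\Lambda_{L_n}-U$. On this event the translated finite-volume measure satisfies
\eqref{GNZ} at parameter $\lambda_n$, with an extra factor $e^{O(t_n)}$ inside
the integral on the right. Thus $\int\min(1,|R_v|)\,\dd\Q=0$. A countable dense
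family of $v$ gives (M1).

A fixed translation changes $\Q_n$ by $O(1/L_n)$ in total variation, which
gives (M2).

Under $\Q_n$, the measure $\Gamma^{-\varepsilon_nu*\xi_\Lambda}$ is a function
of $U$ and $\xi_{\Lambda^c}$, and $U$ is independent of the translated noise.
So (M3) holds with $\varepsilon_n$ in place of $\varepsilon$. It passes to the
limit by means of the test functions
$\varphi_1(\xi_\Lambda)\varphi_2(\xi_{\Lambda^c})\Phi(\Gamma^{-h_\Lambda})$,
with $\varphi_i$ bounded and $\Phi$ continuous. For fixed $\xi$, the error from
replacing $\varepsilon_n$ by $\varepsilon$ tends to zero uniformly in $\Gamma$.
\end{proof}

Let $\mu=\int\Gamma\,\dd\Q^\lambda\in\cP(\Omega)$. The next result shows that
this nonrandom measure describes large systems for all boundary conditions,
including those chosen with knowledge of the disorder.

\begin{thm}\label{Tavg}
Fix $\lambda$. For almost every $\xi$, every $F\in C(\Omega)$ and every
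$\delta>0$,
\[
\limsup_{L\to\infty}\frac1{|\Lambda_L|}\log\sup_{\omega\in\Omega}
\gamma_L\bigg(\Big|\frac1{|\Lambda_L|}\int_{\Lambda_L}F\circ\tau_x\,\dd x
-\mu(F)\Big|\ge\delta\ \bigg|\ \omega\bigg)<0 .
\]
In particular, under every $\Gamma\in\cG(h)$ the spatial averages of $F$
converge almost surely to $\mu(F)$.
\end{thm}

\begin{proof}
A countable family of local functions is dense in $C(\Omega)$. So it suffices
to treat one local $F$ and one $\delta$, and we may assume $\mu(F)=0$. We omit
$\lambda$ from the notation. Since
$|\Lambda_L|^{-1}\E\Gamma_{L,t}(A_L)=\int\Gamma(F)\,\dd\Q_{L,t}$, Proposition
\ref{Plim} gives
\[
\lim_{t\to0}\limsup_{L\to\infty}|\Lambda_L|^{-1}
\big|\E\Gamma_{L,t}(A_L)\big|=0 .
\]
Choose $t\in(0,1)$ such that the upper limit in $L$ is at most $\delta/2$ at
both $t$ and $-t$. The function $V_L(s)=\log\Gamma_{L,0}(e^{sA_L})$ is convex
and vanishes at $0$. So $V_L(s)\le sV_L'(s)=s\,\Gamma_{L,s}(A_L)$, and
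\[
\limsup_{L\to\infty}|\Lambda_L|^{-1}\E V_L(\pm t)\le t\delta/2 .
\]

Resampling $\xi_{Q_j}$ changes $V_L(\pm t)$ by at most $C(\zeta_j+\zeta_j')$,
where $\zeta_j'$ is the resampled value. Only $O(L^2)$ squares matter. The
Efron--Stein inequality therefore gives
$\operatorname{Var}V_L(\pm t)\le CL^2$. Also $\E B_L^2\le CL^2$. By Chebyshev's
inequality and the Borel--Cantelli lemma, almost surely
\[
\limsup_{L\to\infty}|\Lambda_L|^{-1}\{V_L(\pm t)+2B_L\}\le t\delta/2 .
\]
By Lemma \ref{Lbd},
$\gamma_L(e^{\pm tA_L}\,|\,\omega)\le e^{V_L(\pm t)+2B_L}$ for all $\omega$.
Markov's inequality now bounds the upper limit in the theorem by $-t\delta/2$.
The last assertion follows from the DLR equations and the Borel--Cantelli
lemma.
\end{proof}

\section{Orientational order and the pressure}

\subsection{Absence of orientational order}

For $g\in C_c([0,\infty))$ and $m\in\Z$, the bond-orientational order parameter
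is
\[
\Psi_{m,L}(\omega)=\frac1{|\Lambda_L|}\sum_{x\in\omega\cap\Lambda_L}\
\sum_{y\in\omega\setminus x}g(|y-x|)\,e^{im\arg(y-x)} .
\]
For a triangular crystal one takes $m=6$ and $g$ supported near the
nearest-neighbour distance.

\begin{cor}\label{Ciso}
For all $z,\beta,\varepsilon>0$, the measure $\mu$ is invariant under every
isometry of the plane. For almost every $\xi$, every $g$ and every $m\ne0$,
\[
\lim_{L\to\infty}\ \sup_{\Gamma\in\cG(h)}\Gamma\big(|\Psi_{m,L}|^2\big)=0 .
\]
\end{cor}

\begin{proof}
Since $f$ and $u$ are radial, an isometry maps metastates to metastates. By
Theorem \ref{Tuniq} it preserves $\Q^\lambda$, and hence $\mu$.

Take a radial $b\in C_c(\R^2)$ with $\int b=1$, and let
\[
F(\omega)=\sum_{x\in\omega}b(x)\sum_{y\in\omega\setminus x}
g(|y-x|)\,e^{im\arg(y-x)} .
\]
Rotation by an angle $\alpha$ multiplies $F$ by $e^{im\alpha}$, so $\mu(F)=0$.
Uniformly on $\Omega$, the function $\Psi_{m,L}$ is bounded and differs from
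the spatial average of $F$ by $O(1/L)$. Apply Theorem \ref{Tavg} to the real
and imaginary parts of $F$.
\end{proof}

\subsection{Absence of first-order transitions}

Let $p_L(\lambda)=|\Lambda_L|^{-1}\E\log Z_L(h,0;\emptyset)$. Continuity of the
density is the conclusion one expects from \cite{AW}. The next result also
covers the interaction energy, which is not coupled to the disorder.

\begin{cor}\label{Cp}
The pressure $p=\lim_{L\to\infty}p_L$ exists and is continuously differentiable
in $(z,\beta,\varepsilon)$ on $(0,\infty)^3$.
\end{cor}

\begin{proof}
With $b$ as above, consider the observables
\[
\frac1z\la b,\omega\ra,\qquad
-\frac12\sum_{x\in\omega}b(x)\sum_{y\in\omega\setminus x}\phi(|x-y|),\qquad
-\la b\cdot(u*\xi),\omega\ra .
\]
Take their $\Gamma$-means and integrate against $\Q^\lambda_{L,0}$. This gives
the three partial derivatives of $p_L$, up to errors $O(1/L)$ which are locally
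uniform in $\lambda$.

The first and third means are test functions. In the second, approximate $\phi$
in $L^1$ by continuous functions with a common compact support. The error is
uniformly small, because the mean pair correlation function is at most
$z^2M^3\E e^{-2h(0)}$. By Proposition \ref{Plim}, $\nabla p_{L_n}(\lambda_n)$
therefore converges to a limit depending only on $\lambda$ whenever
$L_n\to\infty$ and $\lambda_n\to\lambda$. This means that $\nabla p_L$
converges locally uniformly to a continuous function.

Finally $0\le p_L\le zM\,\E e^{-h(0)}$. Integrating $\partial_zp_L$ from $z_0$
to $z$ and letting $z_0\downarrow0$ shows that $p_L$ converges. The gradient of
the limit is $\lim_L\nabla p_L$.
\end{proof}

\paragraph{Remark 4.1}
\begin{enumerate}
\item[(I)] Theorem \ref{Tuniq} identifies the law of the random state. It does
not assert that $\cG(h)$ consists of a single measure. Likewise, Corollary
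\ref{Ciso} excludes long-range orientational order but gives no decay rate for
orientational correlations.
\item[(II)] Condition {\bf (A)}(i) is used only in Step 1 of Lemma
\ref{Lcont}, and the infinite support of $\pi$ only to differentiate in the
strength of an added impurity. The proof does not cover smooth nonconstant
tails $\phi$, or impurities which all have the same strength.
\end{enumerate}

\end{document}
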